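\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{nott}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pr}[thm]{Example}

\newcommand{\oh}{\mathcal{O}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Esp}{E_{\mathrm{sp}}}
\newcommand{\Pig}{\Pi^{\mathrm{g}}}

\begin{document}

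\title[Shafarevich finiteness in arbitrary linear systems]{Holomorphic top forms and Shafarevich finiteness\\ in arbitrary linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective variety of dimension $n$ over a number field, and suppose that some finite \'etale cover of $Y$ carries a nonzero regular $n$--form. We prove that every linear system on $Y$ has only finitely many members with good reduction outside a given finite set of places. The linear system need not be ample or free of base points, and nothing is assumed about its degree, its monodromy or the Hodge numbers of its members. When $Y$ itself carries the form, we prove the same for singular members: every locally closed subset of a linear system on which the groups $\H^n_c(Y\smallsetminus D)$ form a local system has finitely many integral points. The proof combines period integrals with the Subspace Theorem on finite \'etale covers of the base.
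\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a number field and $S$ a finite set of places of $K$ containing the archimedean ones. Let $\mathscr{Y}$ be a smooth projective scheme over $\oh_{K,S}$ whose generic fiber $Y$ is geometrically connected of dimension $n\geq 1$. An effective divisor $D\subseteq Y$ has \emph{good reduction outside $S$} if its closure in $\mathscr{Y}$ is smooth over $\oh_{K,S}$. The Shafarevich problem for hypersurfaces in $Y$ asks whether a linear system on $Y$ contains only finitely many such divisors, up to automorphisms of $Y$. We solve it for all linear systems on $Y$ when $Y$ has positive geometric genus, or acquires it on an \'etale cover.

\begin{thm}[Theorem~\ref{thm:smooth}]\label{thm:IntroMain}
Assume that $\H^0(Y',\Omega^n_{Y'})\neq 0$ for some connected finite \'etale cover $Y'$ of $Y_{\Kb}$. Then for every line bundle $L$ on $Y$, only finitely many members of $|L|$ have good reduction outside $S$.
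\end{thm}
\noindent No positivity is required of $L$, and $n$ and $K$ are arbitrary.

\begin{rem}
The hypothesis holds when the canonical class of $Y$ is torsion (so for abelian, Calabi--Yau, hyperk\"ahler and Enriques varieties), when $Y$ has maximal Albanese dimension, and when $Y$ is a complete intersection in projective space that is not Fano. For any $Y$ satisfying it we obtain the following (Theorem~\ref{thm:smooth} and Corollary~\ref{cor:degree}).
\begin{enumerate}[(1)]
\item For every nondegenerate projective embedding of $Y$, the complement of the dual variety has finitely many integral points.
\item If $\H^1(Y,\oh_Y)=0$, only finitely many divisors of a given degree have good reduction outside $S$.
\item If $Y$ is an abelian variety, the same holds for ample divisors up to translation.
\end{enumerate}
\end{rem}

\vspace{1em}

The subject begins with Faltings' proof \cite{Faltings} of Shafarevich's conjecture for curves and abelian varieties. Most later cases were reduced to that theorem by attaching an abelian variety to the object in question. In this way Javanpeykar and Loughran \cite{JL}, who formulated the conjecture for complete intersections in projective space, proved it for those of Hodge level at most one and for sextic surfaces. Degenerating families are also used in \cite{CGMP}, to produce irreducible divisors whose complements have few integral points.

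Lawrence and Venkatesh \cite{LV} introduced a method based on $p$--adic period maps that needs no auxiliary abelian variety. They showed that hypersurfaces over $\QQ$ with good reduction outside $S$ are not Zariski dense in their parameter space, provided that the dimension, and then the degree, are large. The method requires large monodromy and inequalities between Hodge numbers. To pass from non--density to finiteness one needs these on every subvariety of the parameter space. Lawrence and Sawin \cite{LS} achieved this for ample hypersurfaces in an abelian variety of dimension at least four, and for most classes in dimension three, using the rank one local systems on the ambient variety. Kr\"amer and Maculan \cite{KM} extended their approach to a large class of subvarieties of abelian varieties. On a simply connected variety such local systems are not available.

\vspace{1em}

We use the cohomology of the complement $Y\smallsetminus D$, and we never determine its monodromy. Smoothness of $D$ serves only to make this cohomology locally constant, and the argument proves the following more general statement.

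\begin{thm}[Theorem~\ref{thm:strata}]\label{thm:IntroStrata}
Assume that $\H^0(Y,\Omega^n_Y)\neq0$. Let $T$ be a locally closed subvariety of a linear system on $Y$ such that the groups $\H^n_c((Y\smallsetminus D_t)(\CC),\QQ)$, $t\in T(\CC)$, form a local system. Then every set of integral points of $T$, over any finite extension of $K$, is finite.
\end{thm}
\noindent The divisors $D_t$ may be singular, reducible or non--reduced. Every linear system on $Y$ is a finite union of such subvarieties $T$. The Severi varieties of divisors with a given number of nodes are examples (Corollary~\ref{cor:nodal}).

Here is the idea of the proof. Let $B$ be a resolution of a positive--dimensional subvariety of $T$ with Zariski dense integral points, and let $\Bb$ be a normal crossings compactification of $B$. Along a boundary component $E$, some classes in $\H^n_c(Y\smallsetminus D)$ \emph{persist}, in the sense that they have compact support in the complement of the limit divisor. The subspace of these classes has either a finite or an infinite orbit under the monodromy group of $B$. We call $E$ \emph{inert} in the first case and \emph{split} in the second.

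A split component breaks into arbitrarily many disjoint pieces on covers that are \'etale over $B$. The Subspace Theorem then shows that integral points have negligible height with respect to it. For this step we follow Corvaja and Zannier, who proved Siegel's theorem by passing to a cover with many points at infinity \cite{CZ1}. Their choice of bases by order of vanishing was developed in higher dimension in \cite{CZ2, Levin, RuVojta}. Covers that make an irreducible boundary reducible were also used by Faltings \cite{Faltings2}.

It remains to show that the split components are large enough to control the height. This is where a nonzero $n$--form $\eta$ on $Y$ enters.

\begin{thm}[Theorem~\ref{thm:big}]\label{thm:IntroBig}
The sum of the split boundary components is a big divisor on $\Bb$.
\end{thm}

To prove this, we use Frobenius weights to find a local system of classes $\gamma$ that persist along all inert components at once and do not all annihilate $\eta$. If $f$ is the varying equation of $D$ and $f_0$ is a fixed one, the integrals
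$$\int_{Y(\CC)}\gamma\wedge\left(\frac{f_0}{f}\right)^k\eta$$
have poles only along split components. They are homogeneous of degree $-k$ in $f$, and at $f=f_0$ they are the periods of $\eta$, so they do not vanish identically. For large $k$ this forces the polar divisor to be big.

Two geometric results are related to this step. Schnell \cite{Schnell} showed that the primitive cohomology of $Y$ is detected by the monodromy of its hyperplane sections when their vanishing cohomology is nonzero. Viehweg and Zuo \cite{VZ} showed that a fibration over $\PP^1$ with total space of non--negative Kodaira dimension has at least three singular fibers. Neither result is used below.

We do not settle the Shafarevich conjecture for hypersurfaces in projective space. Remark~\ref{rem:Pn} indicates where the proof stops in that case.

\vspace{1em}

The paper is organized as follows. In \S\ref{sec:prelim} we prove the height estimate for boundary components that split in covers. Persistent classes are introduced in \S\ref{sec:persistent}, and Theorem~\ref{thm:IntroBig} is proved in \S\ref{sec:periods}. In \S\ref{sec:finiteness} we deduce the finiteness theorems and compare them with earlier results.

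\vspace{1em}

We fix embeddings $K\subseteq\Kb\subseteq\CC$ and a prime $\ell$. All number fields are taken inside $\Kb$. The projective space of lines in a vector space $V$ is denoted by $\PP(V)$. For a Cartier divisor $E$ on a projective variety over a number field, $\lambda_{E,v}$ denotes a Weil function at the place $v$, normalized so that $h_E=\sum_v\lambda_{E,v}$ is an absolute logarithmic height. We use the standard properties of these functions, for which see \cite[Chapter~2]{BG}. Terms $O(1)$ are bounded independently of the point at which they are evaluated.

\section{Preparations}\label{sec:prelim}

\subsection{Integral points and the Subspace Theorem}
Let $B$ be a quasi--projective $K$--scheme. A set $\Sigma\subseteq B(K)$ is \emph{integral} if, for some $S$, there is a separated $\oh_{K,S}$--model $\mathscr{B}$ of $B$ of finite type with $\Sigma\subseteq\mathscr{B}(\oh_{K,S})$. Any two models become isomorphic after enlarging $S$. We call $B$ \emph{arithmetically hyperbolic} if every integral subset of $B(K')$ is finite, for every finite extension $K'/K$. We will use three standard facts.
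\begin{enumerate}[(a)]
\item If $B'\to B$ is proper, the preimage in $B'(K)$ of an integral set is integral. This follows by spreading out and applying the valuative criterion.
\item If $B'\to B$ is finite \'etale and surjective and $\Sigma\subseteq B(K)$ is integral, there is one finite extension $K'/K$ such that every point of $\Sigma$ lifts to $B'(K')$. This follows by spreading out and applying the Hermite--Minkowski theorem.
\item If $B$ is open in a projective variety $\Bb$, $E$ is an effective Cartier divisor on $\Bb$ disjoint from $B$, and $\Sigma\subseteq B(K)$ is integral, then for all sufficiently large finite sets $S$ we have $h_E=\sum_{v\in S}\lambda_{E,v}+O(1)$ on $\Sigma$.
\end{enumerate}

We need the Subspace Theorem of Schmidt and Schlickewei in the following form.

\begin{thm}\label{thm:subspace}
Let $X$ be a geometrically integral projective variety over $K$, let $\mathcal{M}$ be a very ample line bundle on $X$, and put $q=h^0(X,\mathcal{M})$. Let $(s_{j,1},\dots,s_{j,q})$, $1\leq j\leq M$, be bases of $\H^0(X,\mathcal{M})$, and let $S$ be a finite set of places. Then there is a proper closed subset $Z\subsetneq X$ such that
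$$\sum_{v\in S}\max_{j}\sum_{i=1}^q\lambda_{\mathrm{div}(s_{j,i}),v}(x)\leq (q+1)\,h_{\mathcal{M}}(x)+O(1)\qquad\text{for all }x\in X(K)\smallsetminus Z.$$
\end{thm}

This is \cite[Theorem~7.2.2]{BG}, applied to the embedding $X\subseteq\PP^{q-1}$ and to each of the finitely many ways of choosing a basis at every place of $S$. The exceptional hyperplanes meet $X$ in proper closed subsets because $X$ is not contained in a hyperplane.

\subsection{Boundary components that split in covers}\label{subsec:split}
Let $\Bb$ be a smooth projective geometrically connected variety over $K$ of dimension $d\geq1$. Let $B\subseteq\Bb$ be the complement of a simple normal crossings divisor with geometrically irreducible components, and let $E$ be one of these components. By a \emph{Galois cover} we mean the normalization $\rho\colon X\to\Bb_{\Kb}$ of $\Bb_{\Kb}$ in a connected Galois finite \'etale cover of $B_{\Kb}$.

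\begin{lem}\label{lem:disjoint}
For a Galois cover $\rho$, the irreducible components of $\rho^{-1}(E)$ are pairwise disjoint.
\end{lem}

\begin{proof}
It suffices to show that $\rho^{-1}(E)$ is analytically irreducible at each complex point. Take a polydisc in $\Bb(\CC)$ on which the boundary is $t_1\cdots t_r=0$ and $E$ is $t_1=0$. Every connected finite cover of the complement of the boundary in this polydisc is dominated by the cover that extracts $m$--th roots of $t_1,\dots,t_r$, for some $m$. Hence the germ of $X$ at a point above the origin is the quotient of a polydisc germ by a finite group. The preimage of $E$ in it is the image of one coordinate hyperplane, so it is irreducible.
\end{proof}

\begin{prop}\label{prop:height}
Suppose that the number of irreducible components of $\rho^{-1}(E)$ is unbounded as $\rho$ ranges over the Galois covers. Let $A$ be an ample divisor on $\Bb$, let $\Sigma\subseteq B(K)$ be integral, and let $\varepsilon>0$. Then
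$$h_E(x)\leq\varepsilon\, h_A(x)+O(1)$$
for all $x\in\Sigma$ outside a proper closed subset of $\Bb$.
\end{prop}

\begin{proof}
Since $\varepsilon$ is arbitrary, we may replace $A$ by a multiple and assume that $A$ and $A+E$ are very ample. Fix an integer $\tau\geq4/\varepsilon$. Choose a Galois cover $\rho\colon X\to\Bb_{\Kb}$, of degree $\delta$ say, for which the number $M$ of components of $\rho^{-1}(E)$ satisfies
\begin{equation}\label{eq:M}
M>2d\,\tau(1+\tau)^{d-1}\,\frac{(A^{d-1}\cdot E)}{(A^d)}.
\end{equation}
By Lemma~\ref{lem:disjoint} we have $\rho^*E=F_1+\dots+F_M$, where the $F_j$ are pairwise disjoint effective Cartier divisors. After enlarging $K$, we may assume that $X$ and the $F_j$ are defined over $K$ and, by (b), that every $x\in\Sigma$ has a lift $x'\in X(K)$. The divisor $A'=\rho^*A$ is ample. The Galois group permutes the $F_j$ transitively, so
$$(A'^{\,d})=\delta\,(A^d),\qquad (A'^{\,d-1}\cdot F_j)=\frac{\delta}{M}\,(A^{d-1}\cdot E).$$

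We first show that many sections of $NA'$ vanish to high order along a given $F_j$. For integers $N\geq1$ and $0\leq s<\tau N$, restriction to $F_j$ gives
$$h^0(X,NA'-sF_j)-h^0(X,NA'-(s+1)F_j)\leq h^0(F_j,NA'-s\rho^*E).$$
Here we used that $\oh(F_j)$ and $\oh(\rho^*E)$ agree on $F_j$, by disjointness. The line bundles $\oh(A')$ and $\oh(A'+\rho^*E)$ are globally generated, so each has a section that is a non--zero divisor on $F_j$. Multiplying by these sections, we see that the right side is at most
$$h^0(F_j,(1+\tau)NA')=\frac{\delta\,(A^{d-1}\cdot E)}{M}\cdot\frac{((1+\tau)N)^{d-1}}{(d-1)!}+o(N^{d-1}).$$
Summing over $s$, the codimension of $\H^0(X,NA'-\tau NF_j)$ in $\H^0(X,NA')$ is at most
$$\frac{d\,\tau(1+\tau)^{d-1}(A^{d-1}\cdot E)}{M}\cdot\frac{\delta N^d}{d!}+o(N^d).$$
On the other hand, $q:=h^0(X,NA')=(A^d)\,\delta N^d/d!+o(N^d)$. By \eqref{eq:M} we can fix $N$ so large that $NA'$ is very ample and this codimension is at most $q/2$ for every $j$. For each $j$, choose a basis $s_{j,1},\dots,s_{j,q}$ of $\H^0(X,NA')$ in which at least $q/2$ sections have divisor $\geq\tau NF_j$.

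Let $S$ be as in (c), and let $v\in S$. For $i\neq j$ the function $\min(\lambda_{F_i,v},\lambda_{F_j,v})$ is bounded, because $F_i$ and $F_j$ are disjoint. So for every $x\in\Sigma$ there is an index $j$ with
$$\lambda_{F_j,v}(x')\geq\lambda_{E,v}(x)-O(1).$$
Weil functions of effective divisors are bounded below. Hence, for this $j$ and for $x'$ off the divisors of the chosen sections,
$$\sum_{i=1}^q\lambda_{\mathrm{div}(s_{j,i}),v}(x')\geq\frac{q}{2}\,\tau N\,\lambda_{E,v}(x)-O(1).$$
Sum over $v\in S$ and apply (c) and Theorem~\ref{thm:subspace}. For $x'$ outside a proper closed subset $Z\subsetneq X$ we get
$$\frac{q}{2}\,\tau N\,h_E(x)\leq(q+1)N\,h_A(x)+O(1).$$
Since $2(q+1)/(q\tau)\leq4/\tau\leq\varepsilon$ and $h_A$ is bounded below, the proposition holds outside $\rho(Z)$.
\end{proof}

\section{Persistent classes}\label{sec:persistent}

\subsection{Definition and basic properties}

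\begin{nott}\label{nott:setup}
Let $Y$ be a smooth projective geometrically connected variety over $K$ of dimension $n\geq1$. Let $L$ be a line bundle on $Y$ and $V\subseteq\H^0(Y,L)$ a nonzero subspace. For $t\in\PP(V)$ let $D_t$ be the corresponding divisor. Consider
$$\pi\colon\mathcal{U}=\{(y,t)\in Y\times\PP(V)\;|\;y\notin D_t\}\longrightarrow\PP(V).$$
The sheaf $\R^n\pi_!\QQ$ on $\PP(V)(\CC)$ is constructible, with stalks $\H^n_c(Y\smallsetminus D_t,\QQ)$. (We omit the passage to complex points from the notation for singular cohomology.) We say that these groups \emph{form a local system} on a subvariety if the sheaf is locally constant there.

Let $B\subseteq\Bb$ be as in \S\ref{subsec:split}, with possibly empty boundary, and let $b_0\in B(K)$. Let $\phi\colon\Bb\to\PP(V)$ be a morphism that is generically finite onto its image, and write $D_b=D_{\phi(b)}$. Put
$$\F=\phi^*\R^n\pi_!\QQ,\qquad\F_\ell=\phi^*\R^n\pi_!\QQ_\ell.$$
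The first is a sheaf on $\Bb(\CC)$ and the second is an \'etale sheaf on $\Bb$. By Artin's comparison theorem \cite[Exp.~XVI, \S4]{SGA4}, $\F_\ell$ induces $\F\otimes\QQ_\ell$ on $\Bb(\CC)$. Throughout \S\ref{sec:persistent} and \S\ref{sec:periods} we assume that
\begin{center}
$\F$ is locally constant on $B(\CC)$.
\end{center}
Then $\F_\ell$ is lisse on $B$. We set $H=\F_{b_0}$ and $H_\ell=H\otimes\QQ_\ell$. The group $\Gamma=\pi_1(B(\CC),b_0)$ acts on $H$. The \'etale fundamental groups $\Pig=\pi_1(B_{\Kb},b_0)\subseteq\Pi=\pi_1(B,b_0)$ act on $H_\ell$, and $\Gamma$ has dense image in $\Pig$.
\end{nott}

Local sections of $\F\otimes\CC$ have a simple description. An element of the stalk at $z\in\Bb(\CC)$ is represented by a closed smooth $n$--form $\gamma$ on $Y(\CC)$ whose support is disjoint from $D_z$. The support is then disjoint from $D_b$ for all $b$ near $z$, and the germ is $b\mapsto[\gamma]\in\H^n_c(Y\smallsetminus D_b,\CC)$.

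\begin{constr}\label{constr:orbit}
Let $E$ be a boundary component. Choose a dense open subset $E^\circ\subseteq E$ that meets no other boundary component and on which $\F_\ell$ is lisse. For $z\in E^\circ(\CC)$, take a small polydisc $\Delta$ around $z$ to which all elements of $\F_z$ extend. They generate a constant subsheaf of $\F$ on $\Delta\smallsetminus E$. Transporting its stalk along a path in $B(\CC)$ to $b_0$ gives a subspace $P\subseteq H$.

Since $\F$ is locally constant on $E^\circ(\CC)$, points of $E^\circ(\CC)$ near $z$ give the same subsheaf. Since $E^\circ(\CC)$ is connected, the subspaces obtained from all choices of point and path form a single $\Gamma$--orbit. We denote it by $\mathfrak{P}_E$.
\end{constr}

\begin{deff}
The members of $\mathfrak{P}_E$ are the \emph{persistent subspaces} of $E$. The component $E$ is \emph{inert} if $\mathfrak{P}_E$ is finite, and \emph{split} otherwise.
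\end{deff}

\begin{lem}\label{lem:dichotomy}
Let $E$ be a boundary component.
\begin{enumerate}[(1)]
\item If $E$ is split, the number of irreducible components of $\rho^{-1}(E)$ is unbounded as $\rho$ ranges over the Galois covers.
\item If $E$ is inert, then $\Pi$ permutes the subspaces $P\otimes\QQ_\ell$, $P\in\mathfrak{P}_E$.
\end{enumerate}
\end{lem}

\begin{proof}
Construction~\ref{constr:orbit} has an \'etale version. Take a geometric point $\bar z$ of $E^\circ_{\Kb}$, a geometric point $\bar b$ of the strict henselization of $\Bb_{\Kb}$ at $\bar z$ that lies over $B$, and an \'etale path from $\bar b$ to $b_0$ in $B_{\Kb}$. The image of $(\F_\ell)_{\bar z}\to(\F_\ell)_{\bar b}\simeq H_\ell$ is a subspace of $H_\ell$. As $\F_\ell$ is lisse on the irreducible variety $E^\circ_{\Kb}$, these subspaces form a single $\Pig$--orbit $\mathfrak{P}_{E,\ell}$. Taking $\bar z$ to be a complex point and using the comparison theorem, we see that $\mathfrak{P}_{E,\ell}$ contains $P\otimes\QQ_\ell$ for every $P\in\mathfrak{P}_E$.

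Now take $\bar z$ over the generic point of $E$, and $\bar b$ over the generic point of $B$. These choices, with the path, determine a decomposition group of $E$ in the absolute Galois group of $K(B)$ and a map from it to $\Pi$. Let $\Pi_E\subseteq\Pi$ be the image. The map $(\F_\ell)_{\bar z}\to(\F_\ell)_{\bar b}$ is equivariant for the decomposition group, so the resulting subspace $Q\in\mathfrak{P}_{E,\ell}$ is stable under $\Pi_E$.

(1) The stabilizer $G_Q$ of $Q$ in $\Pig$ is closed and of infinite index. Hence the indices $[\Pig:NG_Q]$ are unbounded as $N$ runs over the open normal subgroups of $\Pig$. In the Galois cover with group $\Pig/N$, the number of components above $E$ is the index of a decomposition group of $E_{\Kb}$. That group is contained in the image of $G_Q$, so the number is at least $[\Pig:NG_Q]$.

(2) Since $E$ is geometrically irreducible, $\Pi_E$ surjects onto $\mathrm{Gal}(\Kb/K)$. Thus $\Pi=\Pig\,\Pi_E$, and $\mathfrak{P}_{E,\ell}=\Pig Q=\Pi Q$ is stable under $\Pi$. The finite set $\{P\otimes\QQ_\ell\;|\;P\in\mathfrak{P}_E\}$ is stable under $\Gamma$, hence by density under $\Pig$. It is therefore all of $\mathfrak{P}_{E,\ell}$.
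\end{proof}

\subsection{Classes that persist along all inert components}
Let $\mathfrak{P}$ be the union of the sets $\mathfrak{P}_E$ over all inert components $E$. This is a finite set. Put
$$P_0=\bigcap_{P\in\mathfrak{P}}P\subseteq H,$$
with $P_0=H$ if $\mathfrak{P}$ is empty. This subspace is stable under $\Gamma$, so it is the stalk of a local subsystem $\mathcal{P}\subseteq\F|_{B(\CC)}$. We now show that $\mathcal{P}$ detects the holomorphic $n$--forms on $Y$.

Extension by zero defines a morphism from $\F$ to the constant sheaf with stalk $\H^n(Y,\QQ)$. Let $\iota\colon H\to\H^n(Y,\QQ)$ be its stalk at $b_0$.

\begin{lem}\label{lem:weights}
We have $\iota(P_0)=\iota(H)\cap\bigcap_{P\in\mathfrak{P}}\iota(P)$.
\end{lem}

\begin{proof}
We may check this after tensoring with $\QQ_\ell$. Write $D=D_{b_0}$. The sequence
$$\H^{n-1}(D_{\Kb},\QQ_\ell)\longrightarrow H_\ell=\H^n_c((Y\smallsetminus D)_{\Kb},\QQ_\ell)\stackrel{\iota}{\longrightarrow}\H^n(Y_{\Kb},\QQ_\ell)$$
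is exact and equivariant for $\mathrm{Gal}(\Kb/K)$. This group acts on $H_\ell$ through the section of $\Pi\to\mathrm{Gal}(\Kb/K)$ given by $b_0$.

Take a geometric Frobenius element at a prime of $K$ outside a sufficiently large finite set. Since $D$ is proper and $Y$ is smooth and proper, its eigenvalues have weights $\leq n-1$ on the left term and weight $n$ on the right term \cite[\S3.3]{WeilII}. By Lemma~\ref{lem:dichotomy}~(2), some positive power $\sigma$ of this element stabilizes $P\otimes\QQ_\ell$ for every $P\in\mathfrak{P}$.

The characteristic polynomials of $\sigma$ on $\ker\iota$ and on $H_\ell/\ker\iota$ are coprime. So there is a decomposition $H_\ell=\ker\iota\oplus H'$ whose projectors are polynomials in $\sigma$. Every $\sigma$--stable subspace $Q\subseteq H_\ell$ therefore satisfies $\iota(Q)=\iota(Q\cap H')$. Since $\iota$ is injective on $H'$, it commutes with intersections of such subspaces.
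\end{proof}

\begin{prop}\label{prop:nonzero}
Let $\eta$ be a nonzero regular $n$--form on $Y$. Then there is a class $\gamma_0\in P_0\otimes\CC$ with $\int_{Y(\CC)}\gamma_0\wedge\eta\neq0$.
\end{prop}

\begin{proof}
Each of the spaces $\iota(H)$ and $\iota(P)$, $P\in\mathfrak{P}$, is of the form
$$\mathrm{im}\big(\H^n_c(Y\smallsetminus D_z,\QQ)\to\H^n(Y,\QQ)\big)=\ker\big(\H^n(Y,\QQ)\to\H^n(D_z,\QQ)\big)$$
for some $z\in\Bb(\CC)$. Restriction to $D_z$ is a morphism of mixed Hodge structures. Since $\dim D_z<n$, we have $F^n\H^n(D_z,\CC)=0$ by \cite[Th\'eor\`eme~8.2.4]{HodgeIII}. Hence the complexified kernel contains the class of $\eta$, and so also that of its complex conjugate $\bar\eta$. By Lemma~\ref{lem:weights} there is $\gamma_0\in P_0\otimes\CC$ with $\iota(\gamma_0)=[\bar\eta]$. Then $\int\gamma_0\wedge\eta=\int\bar\eta\wedge\eta\neq0$.
\end{proof}

\section{Periods of persistent classes}\label{sec:periods}

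We keep Notation~\ref{nott:setup} and fix a nonzero $\eta\in\H^0(Y,\Omega^n_Y)$. In this section all varieties are taken over $\CC$. Let $\Esp$ be the sum of the split boundary components, and write $\oh(1)$ for $\phi^*\oh_{\PP(V)}(1)$. This line bundle is big, because $\phi$ is generically finite onto its image.

\subsection{Period sections}
We use the following results of Deligne \cite[Chapter~II, \S\S5--7]{Deligne}.
\begin{enumerate}[(D1)]
\item The flat bundle attached to a complex local system on $B$ has a canonical extension to an algebraic vector bundle on $\Bb$, with logarithmic connection whose residues have eigenvalues with real parts in $[0,1)$. Near a boundary point where the local monodromy is trivial, a basis of flat sections extends to a basis of this bundle.
\item A horizontal holomorphic map between algebraic flat bundles with regular singularities is algebraic.
\item Let $U\to B$ be a smooth morphism of varieties. Over a dense open subset of $B$, the relative algebraic de Rham cohomology is a vector bundle whose fibers are the cohomology groups of the fibers, and its Gauss--Manin connection has regular singularities.
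\end{enumerate}
Let $\W$ be the canonical extension of the flat bundle attached to the dual local system $(\mathcal{P}\otimes\CC)^\vee$.

\begin{constr}
Fix a nonzero vector $f_0$ in the line $\phi(b_0)\subseteq V$, and an integer $k\geq1$. For $b\in B(\CC)$ and a nonzero vector $f$ in the line $\phi(b)$, the quotient $f_0/f$ is a regular function on $Y\smallsetminus D_b$. Thus $(f_0/f)^k\eta$ is a regular form of top degree there, and in particular it is closed. It defines a linear functional
\begin{equation}\label{eq:period}
\mathcal{P}_b\otimes\CC\longrightarrow\CC,\qquad\gamma\longmapsto\int_{Y(\CC)}\gamma\wedge\left(\frac{f_0}{f}\right)^k\eta.
\end{equation}
This expression is homogeneous of degree $-k$ in $f$, and $f$ ranges over the nonzero vectors in the fiber of $\oh(-1)$ at $b$. So \eqref{eq:period} defines a section $\theta_k$ of $\W\otimes\oh(-k)$ over $B(\CC)$.
\end{constr}

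\begin{prop}\label{prop:section}
For every $k\geq1$ there is an integer $m\geq0$ such that $\theta_k$ is a nonzero element of
$$\H^0\big(\Bb,\;\W\otimes\oh(-k)\otimes\oh(m\Esp)\big).$$
\end{prop}

\begin{proof}
At $b=b_0$ and $f=f_0$, the functional \eqref{eq:period} takes a nonzero value on the class $\gamma_0$ of Proposition~\ref{prop:nonzero}. So $\theta_k\neq0$.

A flat section of $\mathcal{P}\otimes\CC$ near a point of $B(\CC)$ is represented by one form $\gamma$ whose support avoids all nearby divisors $D_b$. The integral \eqref{eq:period} is then holomorphic in $f$. Hence $\theta_k$ is holomorphic on $B(\CC)$.

Next we show that $\theta_k$ is a rational section. Apply (D3) to $\mathcal{U}\times_{\PP(V)}B\to B$, and let $\mathcal{H}$ be the $n$--th de Rham bundle over a suitable dense open subset $B_1\subseteq B$. The algebraic relative $n$--form $(f_0/f)^k\eta$ gives an algebraic section of $\mathcal{H}\otimes\oh(-k)$. Pairing with compactly supported classes is a horizontal map $\mathcal{H}\to\W|_{B_1}$, which is algebraic by (D2). It sends this section to $\theta_k|_{B_1}$. So $\theta_k$ is rational, and its poles lie on the boundary.

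It remains to see that $\theta_k$ has no pole along an inert component $E$. Let $z\in E^\circ(\CC)$ and $\Delta$ be as in Construction~\ref{constr:orbit}. By the definition of $P_0$, the restriction of $\mathcal{P}$ to $\Delta\smallsetminus E$ is contained in the constant subsheaf generated by $\F_z$. So $\mathcal{P}$ is constant on $\Delta\smallsetminus E$, with a basis represented by closed forms $\gamma_1,\dots,\gamma_r$ whose supports are disjoint from $D_z$. By (D1), the dual basis extends to a basis of $\W$ on $\Delta$.

Shrink $\Delta$ so that these supports avoid $D_b$ for every $b\in\Delta$, and choose a holomorphic generator $b\mapsto f_b$ of $\oh(-1)$ on $\Delta$. In the resulting trivialization, the coordinates of $\theta_k$ are the functions
$$b\longmapsto\int_{Y(\CC)}\gamma_i\wedge\left(\frac{f_0}{f_b}\right)^k\eta.$$
They are holomorphic on all of $\Delta$, which proves the claim.
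\end{proof}

\subsection{Consequence for the boundary}

\begin{thm}\label{thm:big}
The divisor $\Esp$ is big. In particular, there is at least one split component.
\end{thm}

\begin{proof}
Choose an ample divisor $A$ such that $\W^\vee\otimes\oh(A)$ is globally generated. Since $\oh(1)$ is big, we can then choose $k$ such that $\oh(k)\otimes\oh(-A)$ is big. Let $m$ be as in Proposition~\ref{prop:section}. By global generation, some map $\W\to\oh(A)$ does not annihilate $\theta_k$. The image of $\theta_k$ is a nonzero section of $\oh(A)\otimes\oh(-k)\otimes\oh(m\Esp)$. If $G$ is its divisor, then
$$\oh(m\Esp)\simeq\big(\oh(k)\otimes\oh(-A)\big)\otimes\oh(G).$$
The right side is big. As $\dim\Bb\geq1$, it follows that $m>0$ and that $\Esp$ is big.
\end{proof}

\section{Finiteness theorems}\label{sec:finiteness}

\subsection{Integral points and good reduction}

\begin{thm}\label{thm:strata}
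Let $Y$ be a smooth projective geometrically connected variety over $K$ of dimension $n\geq1$ with $\H^0(Y,\Omega^n_Y)\neq0$. Let $L$ be a line bundle on $Y$ and $V\subseteq\H^0(Y,L)$ a subspace. Let $T\subseteq\PP(V)$ be a locally closed subvariety on which the groups $\H^n_c(Y\smallsetminus D_t,\QQ)$ form a local system. Then $T$ is arithmetically hyperbolic.
\end{thm}

\begin{proof}
Suppose that, after a finite extension of $K$, there is an infinite integral subset of $T(K)$. Its Zariski closure in $T$ has an irreducible component $T'$ of positive dimension. By (a), $T'$ has a Zariski dense integral set of $K$--points. In particular, $T'$ is geometrically irreducible.

By resolution of singularities there is a birational morphism $\phi$ from a smooth projective variety $\Bb$ onto the closure of $T'$ in $\PP(V)$, such that $B=\phi^{-1}(T')$ is the complement of a simple normal crossings divisor. The morphism $B\to T'$ is proper and birational, so by (a) there is a Zariski dense integral set $\Sigma\subseteq B(K)$. Enlarge $K$ so that the boundary components are geometrically irreducible, and pick $b_0\in\Sigma$. We are now in the situation of Notation~\ref{nott:setup}.

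Let $A$ be an ample divisor on $\Bb$. By Theorem~\ref{thm:big}, there is an integer $r\geq1$ such that $r\Esp-A$ is linearly equivalent to an effective divisor. Hence
$$h_A\leq r\,h_{\Esp}+O(1)$$
outside a proper closed subset of $\Bb$. By Lemma~\ref{lem:dichotomy}~(1), Proposition~\ref{prop:height} applies to every component of $\Esp$. Summing over these components gives
$$h_{\Esp}\leq\frac{1}{2r}\,h_A+O(1)$$
on $\Sigma$, again outside a proper closed subset. So $h_A$ is bounded on the points of $\Sigma$ outside a proper closed subset of $\Bb$. There are finitely many such points by Northcott's theorem. This contradicts the density of $\Sigma$.
\end{proof}

Let $\mathscr{Y}/\oh_{K,S}$ and $Y$ now be as in the introduction.

\begin{thm}\label{thm:smooth}
Assume that some connected finite \'etale cover of $Y_{\Kb}$ carries a nonzero regular $n$--form, and let $L$ be a line bundle on $Y$. Then:
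\begin{enumerate}[(1)]
\item The open subset $T\subseteq|L|$ of smooth members is arithmetically hyperbolic.
\item Only finitely many members of $|L|$ have good reduction outside $S$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) After enlarging $K$, the cover $g\colon Y'\to Y$ is defined over $K$. View $V=\H^0(Y,L)$ as a subspace of $\H^0(Y',g^*L)$. The divisors $g^{-1}(D_t)$, $t\in T$, form a smooth proper family. By Ehresmann's theorem, their complements in $Y'$ form a topologically locally trivial family. So Theorem~\ref{thm:strata} applies to $Y'$, $V$ and $T$.

(2) We may enlarge $S$. Assume that $\oh_{K,S}$ is a principal ideal domain, and extend $L$ to a line bundle $\mathscr{L}$ on $\mathscr{Y}$. The module $\mathscr{V}=\H^0(\mathscr{Y},\mathscr{L})$ is free. Let $\mathscr{T}\subseteq\PP(\mathscr{V})$ be the locus over which the zero scheme of the universal section is smooth of relative dimension $n-1$. It is open because $\mathscr{Y}$ is proper, and its generic fiber is $T$.

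Let $D\in|L|$ have good reduction outside $S$, with closure $\mathscr{D}$. The fibers of $\mathscr{Y}$ over the primes of $\oh_{K,S}$ are smooth and connected, so they are prime divisors, and they are principal. Hence $\oh(\mathscr{D})\simeq\mathscr{L}$, and $\mathscr{D}$ is the zero scheme of a section $f\in\mathscr{V}$. As $\mathscr{D}$ contains no fiber, $f$ is primitive. As $\mathscr{D}$ is smooth, $[f]$ lies in $\mathscr{T}(\oh_{K,S})$. This set is finite by (1).
\end{proof}

For a nondegenerate embedding $Y\subseteq\PP^N$, the complement of the dual variety is a closed subvariety of the locus $T\subseteq|\oh_Y(1)|$. So it is arithmetically hyperbolic as well.

\begin{cor}\label{cor:degree}
Let $Y$ be as in Theorem~\ref{thm:smooth}. Fix a polarization of $Y$ and an integer $e$.
\begin{enumerate}[(1)]
\item If $\H^1(Y,\oh_Y)=0$, only finitely many divisors of degree $e$ on $Y$ have good reduction outside $S$.
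\item If $Y$ is an abelian variety, the ample divisors of degree $e$ with good reduction outside $S$ lie in finitely many orbits under translation by $Y(K)$.
\end{enumerate}
\end{cor}

\begin{proof}
Effective divisors of degree $e$ form a bounded family, so they lie in finitely many classes of $\mathrm{NS}(Y_{\Kb})$. In case (1), $\mathrm{Pic}(Y)$ injects into this group, and Theorem~\ref{thm:smooth} applies to each of the finitely many line bundles that occur.

In case (2), enlarge $S$ so that $\mathscr{Y}$ is an abelian scheme. Translations by $Y(K)$ then preserve good reduction. The line bundles on $Y$ in a given ample class, if there are any, form a torsor under $Y^\vee(K)$, on which $Y(K)$ acts through an isogeny $Y\to Y^\vee$. By the Mordell--Weil theorem there are finitely many orbits. Apply Theorem~\ref{thm:smooth} to one line bundle in each.
\end{proof}

\begin{cor}\label{cor:nodal}
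Assume that $\H^0(Y,\Omega^n_Y)\neq0$, and let $\delta\geq0$. Let $T\subseteq|L|$ be a locally closed subvariety each of whose geometric members has exactly $\delta$ singular points, all of them ordinary double points. Then $T$ is arithmetically hyperbolic.
\end{cor}

\begin{proof}
Let $t_0\in T(\CC)$. By the Morse lemma with parameters, near each double point of $D_{t_0}$ the family has an equation $x_1^2+\dots+x_n^2=c(t)$ in suitable relative coordinates. Away from these $\delta$ points the nearby members are smooth. Since each member has $\delta$ singular points, all the functions $c$ vanish on $T(\CC)$ near $t_0$. So the family of pairs $(Y,D_t)$ is analytically trivial near every point of $Y\times\{t_0\}$. As $Y$ is proper, the groups $\H^n_c(Y\smallsetminus D_t,\QQ)$ form a local system on $T$, and Theorem~\ref{thm:strata} applies.
\end{proof}

\subsection{Comparison with earlier results}
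Table~\ref{table} compares Theorem~\ref{thm:smooth} with the results for smooth hypersurfaces discussed in the introduction.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|p{2.1cm}|p{4.3cm}|p{3.9cm}|p{3.1cm}|}
\hline
 & Ambient variety & Hypersurfaces & Conclusion\\
\hline
Theorem~\ref{thm:smooth} & $p_g>0$ on a finite \'etale cover & any linear system & finite\\
\hline
\cite{LS} & abelian, of dimension $\geq3$ & an ample class, with exceptions in dimension $3$ & finite up to translation\\
\hline
\cite{LV} & $\PP^n$ over $\QQ$, $n$ large & degree large in terms of $n$ & not Zariski dense\\
\hline
\cite{JL} & $\PP^n$ & Hodge level $\leq1$; sextic surfaces & finite up to isomorphism\\
\hline
\end{tabular}
\medskip
\caption{Hypersurfaces with good reduction outside $S$}\label{table}
\end{table}

Corollary~\ref{cor:degree}~(2) recovers the finiteness theorem of \cite{LS} and has no exceptional classes. The results of \cite{LV} and \cite{JL} concern an ambient variety outside our range, and \cite{KM} treats higher codimension, which we do not. Our theorems are ineffective, because they rely on the Subspace Theorem.

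\begin{pr}
Some hypothesis on $Y$ is needed in Theorem~\ref{thm:smooth}. Let $Y$ be obtained from $\PP^1\times\PP^1$ by any sequence of blow--ups of rational points lying over $0$ and $\infty$ in the first factor. The smooth members of the pencil $Y\to\PP^1$ include all fibers over $\mathbb{G}_m$. For $S$ large, every $S$--unit gives a member with good reduction outside $S$.
\end{pr}

\begin{rem}\label{rem:Pn}
Proposition~\ref{prop:height} and Lemmas~\ref{lem:dichotomy} and \ref{lem:weights} hold for every $Y$. The form $\eta$ is first used in Proposition~\ref{prop:nonzero}, where it supplies a nonzero class of $\H^n(Y)$ that restricts to zero on every member of the linear system, however singular. For ample linear systems on $Y=\PP^n$ there is no such class, and we do not know whether the analogue of Theorem~\ref{thm:big} holds on subvarieties of the moduli space of smooth hypersurfaces.
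\end{rem}

\end{document}
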